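# Bordered $HF^-$ in every genus using crossingless matchings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a pairing theorem for the minus version of Heegaard Floer homology along a separating surface of any genus. To the surface of genus $k$ we associate an $A_\infty$-algebra, free of finite rank over $\mathbb F_2[[U]]$, with one idempotent for each crossingless matching of $2k+2$ points. To a bordered three-manifold we associate a perfect module, well defined up to quasi-isomorphism. The tensor product of two such modules is the ungraded complex $\mathbf{CF}^-$ of the glued manifold. When one side contains a knot, the same construction gives its full knot Floer complex over $\mathbb F_2[[U,V]]$.

## 1. Introduction

Ozsváth and Szabó associate to a closed oriented three-manifold $Y$ a chain complex $\mathbf{CF}^-(Y)$ over $\mathbb F[[U]]$, where $\mathbb F=\mathbb F_2$ [OS04a]. For knots there is a refinement $\mathbf{CFK}^-$ over $\mathbb F[[U,V]]$ [OS04b, Ras03]. Setting a variable to zero gives the *hat* theories. These are easier to handle, but the correction terms, the invariants of closed four-manifolds and the concordance invariant $\Upsilon$ are all defined from the unspecialized complexes.

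For the hat theories there is a general cut-and-paste method. Lipshitz, Ozsváth and Thurston assign an algebra to a surface of any genus and modules to the three-manifolds it bounds, and they recover $\widehat{CF}$ of a union as a tensor product [LOT18]. Auroux interprets this in terms of Fukaya categories of symmetric products [Aur10].

For the minus theory, work has concentrated on the torus. Lipshitz, Ozsváth and Thurston construct weighted $A_\infty$-modules for manifolds with torus boundary and have announced a pairing theorem for them [LOT23]. Sethi describes these modules for the $(p,1)$-cables, in order to compute unspecialized complexes of satellites by means of that theorem [Set25]. Zemke proves a gluing formula along tori using the link surgery formula [Zem21, Zem23], and Hanselman conjectures one in terms of immersed curves [Han23]. To our knowledge, no pairing theorem for $\mathbf{CF}^-$ of arbitrary bordered manifolds has appeared in genus two or more.

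In this paper we prove one in every genus. Let $F$ be a closed surface of genus $k\ge1$. We construct an $A_\infty$-algebra $\mathcal B_k$ which has zero differential and is free of finite rank over $\mathbb F[[U]]$. Its idempotents correspond to the crossingless matchings of $2k+2$ points. To compact connected oriented three-manifolds with $\partial Y_1=F=-\partial Y_2$ we assign a right module $A(Y_1)$ and a left module $D(Y_2)$, both of finite rank. They are perfect (Proposition 4.3), they are invariants of the bordered manifolds (Theorem 4.4), and they satisfy
$$\mathbf{CF}^-(Y_1\cup_FY_2)\simeq A(Y_1)\otimes_{\mathcal B_k}D(Y_2)$$
(Theorem 5.2). If $Y_1$ contains a knot, the same formula computes its complex over $\mathbb F[[U,V]]$ (Theorem 5.3). This covers satellites with arbitrary patterns, and their higher genus analogues such as infection by string links.

In Section 2 we collect the known results that we use. In Section 3 we construct functors which add handles to a Heegaard surface, show that the crossingless matchings split-generate all handlebodies, and define the algebra and modules. In Section 4 we prove perfectness and invariance. In Section 5 we prove the pairing theorems.

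Several of the ideas have earlier sources. In unpublished work on monopole Floer homology, Baldwin and Bloom showed that bordered three-manifolds are finitely generated under surgery triangles. The plan of deducing a pairing theorem from such a statement is theirs. Their finiteness result is reported by Culler, who computes the resulting Grothendieck group [Cul14]. Lekili and Perutz announced modules over Fukaya categories of symmetric products, defined using quilts, and studied the algebra of two curves on the torus [LP11]. Cohen studies an algebra built from the same handlebodies as ours in the hat theory, and relates it to Khovanov's arc algebra [Coh24]. Our use of a positive relation among Dehn twists adapts Seidel's split-generation criterion [Sei08].

The results have three limitations. The complexes are ungraded, so we do not recover the $\mathrm{spin}^c$ splitting or the Maslov grading, although the usual concordance invariants of knots in $S^3$ are still determined (Proposition 5.4). The operations count holomorphic polygons, and we give no combinatorial formula for them. Finally, we do not identify our genus one modules with the weighted modules of [LOT23], so we do not prove the particular pairing theorem announced there.

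## 2. Heegaard Floer homology and handlebodies

### 2.1. Algebraic preliminaries

Let $R=\mathbb F[[U]]$. All complexes are ungraded and consist of free modules over $R$, or over $\mathbb F[[U,V]]$ in Section 5.2. These rings have finite global dimension, so quasi-isomorphisms of such complexes are homotopy equivalences. If two complexes are homotopy equivalent to finitely generated ones, then by Nakayama's lemma a map between them is a quasi-isomorphism exactly when it is one modulo the maximal ideal.

We follow [Sei08] for $A_\infty$-categories, but compose morphisms from left to right. An object $x$ gives a right module $h^x=\hom(x,-)$ and a left module $h_x=\hom(-,x)$. Tensor products are derived, and $L\otimes h_x\simeq L(x)$. A functor $\Phi$ gives a restriction functor $\Phi^*$ on modules. On right modules it has the left adjoint
$$(\Phi_!L)(y)=L\otimes\Phi^*h_y.$$

A module is *perfect* if it is a homotopy summand of a finite iterated cone of representable modules. A set of objects *split-generates* if every object is a summand of a finite iterated cone of its members. Restricting modules to a split-generating full subcategory preserves perfectness and tensor products.

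We use the localization $\mathcal O[C^{-1}]$ of a category at a set of closed morphisms. Strict functors preserving these sets descend to the localizations.

**Lemma 2.1** ([GPS20, §3.1 and the proof of Lemma 3.37]). *A module on which $C$ acts by quasi-isomorphisms extends naturally to $\mathcal O[C^{-1}]$, with quasi-isomorphic values. Suppose that $y=y_0\to y_1\to\cdots$ is a sequence in $C$, and that $C$ acts by isomorphisms on $\varinjlim H\hom_{\mathcal O}(-,y_i)$. Then*
$$H\hom_{\mathcal O[C^{-1}]}(x,y)=\varinjlim H\hom_{\mathcal O}(x,y_i).$$

### 2.2. Holomorphic polygons

Let $(\Sigma,z)$ be a closed oriented pointed surface of genus $g$. An *attaching set* consists of $g$ disjoint circles in $\Sigma\setminus\{z\}$ with connected complement. It determines a handlebody bounded by $\Sigma$. A *meridian* is a curve bounding a disk in the handlebody, and we identify handlebodies with the same meridians. Attaching sets for the same handlebody are related by isotopies and handleslides missing $z$ [OS04a]. We write $X\cup X'$ for the closed manifold formed from two handlebodies.

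Let $P$ be a countable family of attaching sets, each with a real number called its *level*. A *chain* is a sequence $x_0,\dots,x_d$ in $P$ with $d\ge1$ and strictly increasing levels. We assume that each chain is in general position and weakly admissible.

We work in the cylindrical setting and use its standard transversality, compactness and gluing theory [Lip06]. A *datum* assigns to each chain a family of complex structures on $\Sigma$, parametrized by the points of the $(d+1)$-gons $\Delta$. This gives almost complex structures on $\Sigma\times\Delta$. The families are translation invariant when $d=1$, and are consistent under degenerations of $\Delta$. As in [AS10], we impose consistency asymptotically, to infinite order, so that a datum can be perturbed over any interior point of a polygon.

A datum is *regular* if all moduli spaces of embedded curves are transversally cut out. We include here the curves that use only some of the circles in each attaching set. Counting rigid curves with weight $U^{n_z}$ then defines a strictly unital $A_\infty$-category $\mathcal O(P)$. In it, $\hom(x,y)=\mathbf{CF}^-(x,y)$ if $y$ has higher level than $x$, $\hom(x,x)=R\cdot1$, and all other morphism spaces vanish.

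For a class $\psi$ of $(d+1)$-gons, let $\dim\psi=\mu(\psi)+d-2$ be the expected dimension, taken modulo translation if $d=1$. Suppose that $\psi$ breaks into polygon classes $\psi_i$, together with closed components and boundary degenerations of total multiplicity $n$ at $z$. Then
$$\dim\psi+1=\sum_i(\dim\psi_i+1)+2n.\tag{2.2}$$
So, for a regular datum, a class with a broken holomorphic representative has $\dim\psi\geq0$ unless it is the class of a constant bigon.

### 2.3. Triangles and handles

A curve $c$ is *primitive* in a handlebody $X$ if some meridian $b$ meets it transversally in one point. The boundary of a neighborhood of $b\cup c$ is then a meridian, so $X$ has an attaching set $\beta'\cup\{b\}$ with $\beta'$ disjoint from $c$. Let $Z$ be the handlebody of $\beta'\cup\{c\}$, and let $\tau_c$ be the Dehn twist about $c$. We call $(X,\tau_cX,Z)$ a *triad*. Note that $(\tau_c^{-1}X,X,Z)$ is also a triad.

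We rely on the following results. The handedness of Dehn twists is chosen so that (H3) holds as written.

**(H1)** If $x$ and $y$ determine the same handlebody, then $\mathbf{CF}^-(x,y)$ contains a cycle that reduces modulo $U$ to a representative of the top class of $\widehat{HF}(\#^gS^1\times S^2)$. We call any such cycle a *continuation cycle*. Multiplication by it, on either side, is a homotopy equivalence and induces the usual identification of the groups $\widehat{HF}$ [OS04a, OS06].

**(H2)** Under the triangle product, $\mathbf{HF}^-(X\cup X)$ is the exterior algebra $\Lambda^*R^g$. Indeed, it is freely generated from the unit by the action of $\Lambda^*H_1$, and triangle maps commute with that action [OS04a, OS03].

**(H3)** For a triad $(X,X',Z)$, there is a closed morphism $X\to X'$ whose cone is isomorphic to $Z$. This is what the proof of the surgery exact sequence shows [OS05, §4]. See [MO10] for power series coefficients, and [LP11] and [Zem23, §1.1] for this formulation.

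**(H4)** Attach a handle with belt circle $a$ in the region of $z$ of a diagram $(\Sigma,\alpha,\gamma,z)$. Two translates of $a$ meet in points $\theta^+$ and $\theta^-$, and $x\mapsto x\times\theta^+$ is the one-handle map
$$\widehat{HF}(\alpha,\gamma)\to\widehat{HF}(\alpha\cup a,\gamma\cup a).$$
Suppose that $\gamma\cup a$ and $\beta'\cup a$ determine the same handlebody, and that $b$ misses $\beta'$ and meets $a$ once. Multiplication by the top class of $\widehat{HF}(\beta'\cup a,\beta'\cup b)$ is the map of a two-handle attached along the core dual to $a$. This two-handle cancels the one-handle, so the composite
$$\widehat{HF}(\alpha,\gamma)\to\widehat{HF}(\alpha\cup a,\beta'\cup b)$$
is an isomorphism [OS06, §4]. The same holds for $\widehat{HFK}$ when the handles are attached in the exterior of the knot [Juh16].

**(H5)** $\dim\widehat{HF}(T^3)=6$ [OS03].

## 3. Description of the modules with handlebodies

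### 3.1. Motivation

On the torus, every slope is reached through triads from two slopes $a$ and $b$ at distance one. By (H3), every solid torus is therefore an iterated cone of copies of these two. If $Y_1$ has torus boundary, its two corresponding fillings, together with the polygon maps between them, determine $\mathbf{CF}^-$ of all of its fillings.

To replace the solid torus by an arbitrary bordered manifold, we need two things. The first is a way to compare polygon counts on Heegaard surfaces of different genera, in which the order of adding handles does not matter. The second is a finite set of generating handlebodies in each genus.

### 3.2. Adding handles

Let $F^\circ\subset F$ be the complement of an open disk containing $z$. Inside that disk, attach disjoint half-disks $E_1,E_2,\dots$ to $\partial F^\circ$, missing $z$ and leaving an arc of $\partial F^\circ$ free. We call these *tabs*. Each tab contains two disjoint coordinate disks $\{|\zeta|\le1\}$, whose centers are its *feet*.

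For a finite set $I\subset\mathbb N$, form $\Sigma_I$ from $F$ as follows. For each $j\in I$, remove the feet of $E_j$ and join the two resulting ends by a cylinder $[-1,1]\times S^1$, with core circle $a_j$. Let $\Sigma_I^\circ$ be the union of $F^\circ$ with the tabs and cylinders indexed by $I$. Its complement is a disk containing $z$ and the unused tabs. If $I\subset K$, then $\Sigma_I$ with the feet indexed by $K\setminus I$ removed is an open subset of $\Sigma_K$.

Fix a one-form $\lambda$ on the union of the $\Sigma_I^\circ$ such that $d\lambda$ is an area form, standard on each cylinder, and $\int_{a_j}\lambda=0$. Attaching sets on $\Sigma_I$ will lie in $\Sigma_I^\circ$ and be *exact*, meaning that $\lambda$ has integral zero on each circle. Every handlebody has such a representative, because shearing along a dual curve changes the integral on one circle by any desired amount. Periodic domains then have area zero, so all chains are weakly admissible.

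By translates of $a_j$ we mean generic small graphs $s=u\cos t+v\sin t$ in the cylinder. Any two of them meet in two points $\theta^\pm$ and bound two *small bigons* from $\theta^+$ to $\theta^-$. Data on $\Sigma_I$ are always required to be standard on the coordinate disks of the unused tabs.

Let $I\subset K$, and take a chain on $\Sigma_I$ with a regular datum $\mathcal J$. Add a translate of $a_j$ to each attaching set, for each $j\in K\setminus I$. For a generator $x$ on $\Sigma_I$, write $x\theta$ for the generator obtained by adding $\theta^+$ in each new cylinder.

**Definition 3.1.** The *free region* of radius $\epsilon$ is the union of the new cylinders and the punctured disks of radius $\epsilon$ about their feet. A datum on $\Sigma_K$ is *$\epsilon$-pinched over $\mathcal J$* if, for the chain and its subchains, it agrees with $\mathcal J$ outside the free region.

A generic $\epsilon$-pinched datum is regular. Indeed, the components of a curve which avoid the free region form a $\mathcal J$-holomorphic curve, which is already regular. Every other nontrivial component passes through the free region, where the datum can be perturbed. The same reasoning applies to paths of data.

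For long necks of constant length, formulas like the following are standard; see [MO10], [Zem15, §8] and [HHSZ22, §5]. We need to allow an arbitrary datum in the free region.

**Lemma 3.2.** *For each $N$ there is an $\epsilon>0$ such that, for every regular datum $\epsilon$-pinched over $\mathcal J$,*
$$\mu_d(x_1\theta,\dots,x_d\theta)\equiv\mu_d(x_1,\dots,x_d)\,\theta\pmod{U^N}.$$

*Proof.* A class $\psi'$ on $\Sigma_K$ restricts to a class $\psi$ on $\Sigma_I$, and to a class on each of the spheres obtained by capping off the new cylinders. All the new feet have multiplicity $n=n_z(\psi)$. The two poles of each sphere contribute $4n$ to the Maslov index, and the two connected sums subtract $4n$. Hence
$$\dim\psi'=\dim\psi+\nu_{\rm out}-\nu_{\rm in},\tag{3.3}$$
where $\nu_{\rm out}$ and $\nu_{\rm in}$ count the occurrences of $\theta^-$ in the output and the inputs.

*Step 1: the classes that contribute.* The chain and its subchains carry finitely many positive classes $\psi'$ with $n_z<N$. We claim that, for small $\epsilon$, if one of them is represented for some $\epsilon$-pinched datum, regular or not, then $\psi$ has a broken $\mathcal J$-holomorphic representative.

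To see this, suppose that $\psi'$ has representatives for a sequence $\epsilon\to0$. Outside the free regions these curves are $\mathcal J$-holomorphic, with bounded energy and genus. Compactness and removal of singularities at the feet give a broken curve in the class $\psi$, as in [Lip06, §12]. This uses nothing about the data inside the free regions, and the claim follows.

Fix such an $\epsilon$. For each represented class, either $\dim\psi\ge0$, or $\psi$ is constant and $\psi'$ is a sum of small bigons. Now suppose that $\dim\psi'=0$ and $\nu_{\rm in}=0$. In the second case $\psi'$ is a single small bigon, and these cancel in pairs. In the first case, (3.3) forces $\dim\psi=0$ and $\nu_{\rm out}=0$.

It remains to fix $\psi$ with $\dim\psi=0$ and to prove that
$$\sum_{\psi'}\#\mathcal M(\psi')=\#\mathcal M(\psi),\tag{3.4}$$
where the sum runs over the classes restricting to $\psi$ with $\theta^+$ at every corner.

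*Step 2: independence of the datum.* Join two regular $\epsilon$-pinched data by a generic path of $\epsilon$-pinched data. Consider an end of the resulting one-dimensional moduli space, and apply (2.2) to the restrictions of its pieces to $\Sigma_I$. The left side is $1$. By Step 1, each nonconstant restricted class contributes at least $1$ to the right side, and each constant one contributes $0$.

So there are no closed components or boundary degenerations, and exactly one piece has nonconstant restriction. The other pieces consist of small bigons. They lie at the inputs, since a small bigon cannot end at $\theta^+$. By (3.3), the main piece has dimension equal to minus the number of these bigons. In a generic path this dimension is at least $-1$. Thus each end splits off exactly one small bigon, and the ends cancel in pairs. The left side of (3.4) is therefore independent of the datum.

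*Step 3: the count.* Choose a generic point in each disk of radius $\epsilon$. The finitely many curves in $\mathcal M(\psi)$ cross these points transversally, over distinct points of the polygon. Use the datum obtained by joining the spheres to $\Sigma_I$ at these points, with long necks.

By the gluing theorem ([Lip06, Appendix A], [OS08, §5]), the left side of (3.4) counts curves $u\in\mathcal M(\psi)$ together with a matching curve in each sphere. A matching curve is a holomorphic map from the polygon of $u$ to the sphere, with boundary on the translates of $a_j$, corners at $\theta^+$, and prescribed preimages of the two poles.

The number of matching curves modulo $2$ does not depend on the polygon or on the prescribed points, because the only degenerations in codimension one split off one of two cancelling small bigons. Move the prescribed points to the boundary one at a time. Each splits off a hemisphere, and there is exactly one such disk through a given boundary point and containing the given pole. We are left with no prescribed points. Degenerating the polygon into triangles then gives the coefficient of $\theta^+$ in the product $\theta^+\cdots\theta^+$, which is $1$. This proves (3.4). $\square$

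### 3.3. The categories

**Proposition 3.5.** *There are $A_\infty$-categories $\mathcal F_I$ over $R$, and functors $\Phi_{IK}:\mathcal F_I\to\mathcal F_K$ for $I\subset K$ with $\Phi_{II}=\mathrm{id}$, having the following properties.*

1. *The objects of $\mathcal F_I$ are attaching sets on $\Sigma_I$. Every handlebody occurs, and objects with the same handlebody are isomorphic. The morphism complexes are homotopy equivalent to the Heegaard Floer complexes, composition in homology is the triangle product, and* (H2) *and* (H3) *hold in $\mathcal F_I$.*
2. *The functor $\Phi_{IK}$ adds the circles $a_j$ for $j\in K\setminus I$. Modulo $U$, it induces the one-handle maps on homology.*
3. *For $I\subset J\subset K$ there is a natural isomorphism $\Phi_{JK}\circ\Phi_{IJ}\cong\Phi_{IK}$ whose components reduce modulo $U$ to the top classes.*

*Proof.* **Objects.** Choose families $Q_I$ of exact attaching sets on $\Sigma_I$ in which every handlebody occurs infinitely often. Give the members of $\bigsqcup_IQ_I$ distinct positive integer levels. For each level choose a translate of each $a_j$. Make these choices so that curves of different levels are in general position.

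An element of $P_K$ is a flag $I_0\subsetneq\dots\subsetneq I_r=K$, with $r\ge0$, together with some $q\in Q_{I_0}$. Its level is that of $q$. Its attaching set is $q$ together with the translates of $a_j$ of that level, for $j\in K\setminus I_0$. The flag records the stages in which the handles were added. For $I\subsetneq K$, appending $K$ to a flag gives an injection $P_I\to P_K$.

**Data.** For each increasing sequence $\mathbf n=(n_1<\dots<n_{|K|})$ of positive integers, we choose a regular datum $\mathcal J_K^{\mathbf n}$ on $P_K$ with the following property.

> $(*)$ Suppose that $I\subsetneq K$ belongs to the flag of every member of a chain. Then on that chain $\mathcal J^{\mathbf n}_K$ is $(1/n_{|I|+1})$-pinched over the datum which $\mathcal J_I^{(n_1,\dots,n_{|I|})}$ assigns to the chain with its flags truncated at $I$.

We make the choices by induction on $|K|$, and then on the length of the chain. The proper subsets of $K$ common to the flags of a chain are nested. Since $\mathbf n$ is increasing, $(*)$ for the largest of them implies $(*)$ for the others, by induction. That largest set also belongs to the flags of every subchain, so the data already chosen on the boundary of the space of polygons satisfy $(*)$ for it. The space of complex structures on an oriented plane is contractible, so these data extend subject to $(*)$. A generic extension is regular. If there is no common proper subset, we take any regular extension.

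**Limits.** Fix a nonprincipal ultrafilter on $\mathbb N$. The ring $R$ is compact, so every sequence in $R$ has a limit along it. Define $\mathcal O_K$ to have the objects and morphism spaces of $\mathcal O(P_K)$, with structure constants
$$\mu_d=\lim_{n_1}\cdots\lim_{n_{|K|}}\mu_d^{\mathbf n}.$$
The $A_\infty$ relations pass to the limit. By $(*)$ and Lemma 3.2, for a chain coming from $P_I$ the operations on the generators $x\theta$ converge to those of $\mathcal J_I^{(n_1,\dots,n_{|I|})}$ as $n_{|I|+1}\to\infty$, uniformly in the later indices. Hence $x\mapsto x\theta$ is a strict functor $\mathcal O_I\to\mathcal O_K$.

**Localization.** Modulo $U$, the operations of $\mathcal O_K$ on any finite set of chains agree with those of some $\mathcal J^{\mathbf n}_K$. Limits of continuation cycles are continuation cycles. By Nakayama's lemma, (H1) therefore holds in $\mathcal O_K$.

Let $\mathcal F_K$ be the localization of $\mathcal O_K$ at all continuation cycles. Apply Lemma 2.1 to a sequence of representatives of one handlebody whose levels tend to infinity. It shows that
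$$\hom_{\mathcal O_K}(x,y)\to\hom_{\mathcal F_K}(x,y)\tag{3.6}$$
is a quasi-isomorphism whenever $y$ has higher level than $x$. The strict functors preserve continuation cycles, so they descend to functors $\Phi_{IK}$ satisfying (2).

To prove (1), take another generic family $P'$ of exact attaching sets, containing every handlebody at arbitrarily high levels. Give it a single regular datum, independent of $\mathbf n$. Extend the data to $P_K\sqcup P'$, take limits, and localize. By (3.6), the inclusions of $P_K$ and of $P'$ both induce quasi-equivalences. So $\mathcal F_K$ is quasi-equivalent to a category defined by ordinary polygon counts, and (1) follows.

**Composition.** Let $I\subsetneq J\subsetneq K$. Let $\widetilde{\mathcal O}$ be the directed category on $P_I\times\{1,2\}$, with levels and operations pulled back from $\mathcal O_I$. Send the first copy of $P_I$ to $P_K$ by appending $K$, and the second by appending $J$ and then $K$. All the resulting flags contain $I$. By $(*)$ and Lemma 3.2 again, $x\mapsto x\theta$ is a strict functor $\Psi:\widetilde{\mathcal O}\to\mathcal O_K$.

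Let $i_1,i_2$ be the inclusions of the two copies, and let $r$ be the projection to $\mathcal O_I$. After localization, $r$ is a quasi-equivalence by (3.6), and $r\circ i_1=r\circ i_2=\mathrm{id}$. So $i_1\cong i_2$, by a natural isomorphism whose components have the form $c\,c^{-1}$ for two copies of a continuation cycle $c$. Applying $\Psi$ gives (3). $\square$

**Remark 3.7.** Two choices of the families $Q_I$ and the data, in general position with each other, are contained in a third: interleave the levels, and extend the data to mixed chains using $(*)$. The inclusions are quasi-equivalences which commute with the functors $\Phi$. So, up to quasi-equivalence, nothing below depends on these choices. We keep $\lambda$ and the ultrafilter fixed throughout.

### 3.4. Crossingless matchings

Present a surface $\Sigma$ of genus $g\geq1$ as the double cover of $S^2$ branched over points $q_1,\dots,q_{2g+2}$, in cyclic order on the equator. Let $\iota$ be the covering involution. Let $c_i$ be the preimage of the equatorial arc from $q_i$ to $q_{i+1}$, and put $\tau_i=\tau_{c_i}$.

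A crossingless matching $m$ consists of $g+1$ disjoint arcs in the upper hemisphere joining these points in pairs. The preimages of any $g$ of the arcs form an attaching set. All these attaching sets determine the same handlebody $H_m$, the double cover of the ball branched along $m$.

**Lemma 3.8.** *Either $c_i$ is a meridian of $H_m$, or it is primitive in $H_m$ and there is a triad $(H_m,\tau_iH_m,H_{m'})$ with $m'$ a crossingless matching.*

*Proof.* If $m$ joins $q_i$ to $q_{i+1}$, then $c_i$ is a meridian. Otherwise, use the attaching set which omits the arc through $q_{i+1}$. The curve $c_i$ meets only the preimage of the arc through $q_i$, and meets it once. Replacing that circle by $c_i$ gives $H_{m'}$, where $m'$ joins $q_i$ to $q_{i+1}$ and joins their former partners to each other. $\square$

**Theorem 3.9.** *For any such presentation of $\Sigma_I$, the handlebodies $H_m$ split-generate $\mathcal F_I$.*

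*Proof.* Call a set $\mathcal S$ of handlebodies bounded by $\Sigma$ *closed* if it satisfies the following two conditions.

**(G1)** If two members of a triad lie in $\mathcal S$, so does the third.

**(G2)** Suppose that $(X_i,X_{i+1},Z_i)$ are triads for $0\le i<n$, with $X_n=X_0$ and every $Z_i\in\mathcal S$. If $\dim\widehat{HF}(X_0\cup X_i)<2^g$ for some $i$, then $X_0\in\mathcal S$.

We first check that the handlebodies lying in any thick subcategory $\mathcal T$ form a closed set. Condition (G1) is (H3). For (G2), let $f:X_0\to X_0$ be the composite of the morphisms $X_i\to X_{i+1}$. By the octahedral axiom, the cone of every positive power of $f$ lies in $\mathcal T$.

By (H2), once $U$ is inverted $f$ is either a unit or nilpotent. If it were a unit, then $X_0$ would become a retract of each $X_i$. Then $\mathbf{HF}^-(X_0\cup X_i)$ would have rank at least $2^g$, contrary to the hypothesis. Since $\Lambda^*R^g$ is torsion free, $f^N=0$ for some $N$. The cone of $f^N$ is $X_0\oplus X_0$, so $X_0\in\mathcal T$.

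Now let $\mathcal S$ be the smallest closed set containing all the $H_m$. We show by induction on $g$ that it contains every handlebody. The mapping class group acts transitively on handlebodies, so it suffices to show that it preserves $\mathcal S$.

Closedness is invariant under mapping classes. Hence a mapping class which sends every $H_m$ into $\mathcal S$ sends $\mathcal S$ into itself. By Lemma 3.8 and (G1), the twists $\tau_1^{\pm1},\dots,\tau_{2g+1}^{\pm1}$ preserve $\mathcal S$. For $g\le2$ they generate the mapping class group, and we are done.

Let $g\ge3$. We claim that *every handlebody having some $c_i$ as a meridian lies in $\mathcal S$*. Such handlebodies correspond to the handlebodies bounded by the surface obtained by compressing $c_i$, which is the double cover branched over the other $2g$ points. Going from genus $g-1$ to genus $g$, this correspondence takes crossingless matchings to crossingless matchings and triads to triads. It adds a summand $S^1\times S^2$ to each union, which doubles $\dim\widehat{HF}$. The preimage of $\mathcal S$ is therefore closed, and the claim follows by induction.

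Let $c_0$ be one lift of a circle enclosing $q_1,\dots,q_4$ and crossing the equator twice. By Humphries' theorem [FM12], it remains to show that $\tau_{c_0}^{\pm1}H_m\in\mathcal S$ for every $m$.

Suppose that $m$ joins $q_i$ to $q_{i+1}$ for some $i\notin\{4,2g+2\}$. Then $c_i$ is a meridian of $H_m$ disjoint from $c_0$. It is thus a meridian of $\tau_{c_0}^{\pm1}H_m$, and the claim applies.

Every crossingless matching has at least two outermost arcs, and if it has only two then all its arcs are parallel. So the only remaining case is
$$g=3,\qquad m=\{18,\,27,\,36,\,45\}.$$

Here $H_m=S\times[0,1]$, where $S$ is the double cover of a disk branched over $q_1,\dots,q_4$. The surface $S$ is a torus with two boundary circles $\partial_0$ and $\partial_1$, which $\iota$ exchanges. The surface $\Sigma$ is the double of $S$, with $c_0=\partial_0$. The doubles of properly embedded arcs in $S$ are meridians of $H_m$.

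Cut $S$ into a disk using one arc from $\partial_0$ to $\partial_1$ and two arcs with both ends on $\partial_1$. This shows that $c_0$ is primitive in $H_m$. It gives a triad $(H_m,\tau_{c_0}H_m,X)$, where $X$ is determined by $c_0$ and the doubles of the last two arcs. By (G1), it suffices to prove that $X\in\mathcal S$.

Cap off $\partial_0$ and $\partial_1$ by disks $D_0$ and $D_1$ to get a torus, and write $S^1$ as a union of two intervals $L\cup L'$. Then $T^3$ is the union of the two handlebodies
$$\big((S\cup D_0)\times L\big)\cup\big(D_0\times L'\big)\qquad\text{and}\qquad\big((S\cup D_1)\times L'\big)\cup\big(D_1\times L\big).$$
Their common boundary is the double of $S$. The meridians of the first include $\partial_0$ and the doubles of all arcs with both ends on $\partial_1$, so it is $X$. The second has the same description with $\partial_0$ and $\partial_1$ exchanged, so it is $\iota X$. By (H5),
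$$\dim\widehat{HF}(X\cup\iota X)=6<2^3.\tag{3.10}$$

Each of $c_1,\dots,c_7$ is primitive in $X$. Indeed, $c_4$ meets $c_0$ once. Each of the others is a nonseparating curve in one copy of $S$, so some arc with both ends on $\partial_1$ meets it once. We obtain triads $(X,\tau_jX,W_j)$. The handlebody $W_j$ has $c_j$ as a meridian, so $W_j\in\mathcal S$ by the claim.

Finally, $\iota=\tau_1\cdots\tau_7\tau_7\cdots\tau_1$ [FM12]. Write the square of this word as $\tau_{j_1}\cdots\tau_{j_{28}}=1$, and put $\varphi_i=\tau_{j_1}\cdots\tau_{j_i}$. The triples
$$(\varphi_iX,\ \varphi_{i+1}X,\ \varphi_iW_{j_{i+1}}),\qquad 0\le i<28,$$
are triads. Their third members lie in $\mathcal S$, since each $\varphi_i$ preserves $\mathcal S$. We have $\varphi_{14}X=\iota X$ and $\varphi_{28}X=X$. So (3.10) and (G2) give $X\in\mathcal S$. $\square$

### 3.5. The algebra and the modules

Fix a presentation of $F=\Sigma_\emptyset$ as a branched double cover. If two matchings $m$ and $m'$ together form $c(m,m')$ circles, then $H_m\cup H_{m'}$ is a connected sum of $c(m,m')-1$ copies of $S^1\times S^2$. Its Floer homology is free over $R$, so the $A_\infty$ structure transfers to homology.

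**Definition 3.11.** The algebra $\mathcal B_k$ is the minimal model of $\bigoplus_{m,m'}\hom_{\mathcal F_\emptyset}(H_m,H_{m'})$.

Its rank is $\sum_{m,m'}2^{c(m,m')-1}$, which is $6$ for $k=1$ and $52$ for $k=2$. No limits enter its definition.

A *bordered diagram* is an object of some $\mathcal F_I$. It represents the manifold with boundary $F$ obtained from its handlebody by attaching two-handles along the circles $a_j$, $j\in I$. Every compact connected oriented three-manifold with boundary identified with $\pm F$ arises in this way, from a Heegaard splitting.

**Definition 3.12.** Let $\alpha\in\mathcal F_J$ represent $Y_1$, with $\partial Y_1=F$. Let $\beta\in\mathcal F_I$ represent $Y_2$, with $\partial Y_2=-F$. Set
$$A(\alpha)=\Phi_{\emptyset J}^*h^\alpha,\qquad D(\beta)=\Phi_{\emptyset I}^*h_\beta .$$

These are modules over $\mathcal F_\emptyset$, and we use the same notation for their restrictions to $\mathcal B_k$. By Theorem 3.9, perfectness and tensor products may be computed over either. The values of the modules on $H_m$ are homotopy equivalent to $\mathbf{CF}^-(Y_1\cup H_m)$ and $\mathbf{CF}^-(H_m\cup Y_2)$. By homotopy transfer, both modules over $\mathcal B_k$ have models of finite rank over $R$.

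## 4. Algebraic properties of the modules

### 4.1. Removing one handle

Fix an index $j$. For a finite set $B$ not containing $j$, write $B^+=B\cup\{j\}$.

**Lemma 4.1.** *Let $\beta\in\mathcal F_{B^+}$, and suppose that $a_j$ is either a meridian of $\beta$ or primitive in $\beta$. Then there are an object $\gamma\in\mathcal F_B$ and a closed morphism $e:\Phi_{BB^+}G\to\beta$, where $G=\gamma\oplus\gamma$ in the first case and $G=\gamma$ in the second, with the following property. For every $K\supset B$ not containing $j$ and every $\alpha\in\mathcal F_K$, the composite*
$$\hom(\alpha,\Phi_{BK}G)\xrightarrow{\ \Phi\ }\hom(\Phi_{KK^+}\alpha,\Phi_{BK^+}G)\xrightarrow{\ \cdot\,\Phi(e)\ }\hom(\Phi_{KK^+}\alpha,\Phi_{B^+K^+}\beta)$$
*is a quasi-isomorphism. In the second case, $\gamma$ is the handlebody obtained by attaching a two-handle to $\beta$ along $a_j$.*

Here the composites of functors are identified by Proposition 3.5(3).

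*Proof.* By Nakayama's lemma it suffices to work modulo $U$. The first map is then the one-handle map, and the identifications are the usual ones. We also use the fact that $\mathbf{HF}^-\to\widehat{HF}$ is onto for connected sums of copies of $S^1\times S^2$.

If $a_j$ is a meridian, then $\beta$ has the same handlebody as $\gamma\cup a_j$ for some $\gamma$. Let the two components of $e$ be cycles reducing to $\Theta\times\theta^+$ and $\Theta\times\theta^-$, where $\Theta$ is the top class. The handle lies in the region of $z$, so modulo $U$ the triangle counts split as tensor products. The composite is
$$(x,y)\mapsto x\times\theta^++y\times\theta^-,$$
which is an isomorphism.

If $a_j$ is primitive, choose an attaching set $\beta'\cup b$ for $\beta$, with $\beta'$ disjoint from $a_j$ and $b$ meeting $a_j$ once. Choose $\gamma$ so that $\gamma\cup a_j$ and $\beta'\cup a_j$ have the same handlebody. Then $\gamma$ is the result of attaching the two-handle. Let $e$ be a cycle reducing to the top class. Then $\Phi(e)$ also reduces to the top class, and the composite is an isomorphism by (H4). $\square$

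Taking $K=B$, we see that $e$ induces the first of the quasi-isomorphisms
$$h_G\simeq\Phi_{BB^+}^*h_\beta,\qquad h^G\simeq\Phi_{BB^+}^*h^\beta.\tag{4.2}$$
The second has the same proof, using a morphism $\beta\to\Phi G$ and applying (H4) with the orientation of the Heegaard surface reversed.

### 4.2. Finiteness

**Proposition 4.3.** *The modules $A(\alpha)$ and $D(\beta)$ are perfect.*

*Proof.* Present $\Sigma_{B^+}$ as a branched double cover with $c_1=a_j$. By Theorem 3.9 and Lemma 3.8, $\mathcal F_{B^+}$ is split-generated by objects to which Lemma 4.1 applies. By (4.2), $\Phi_{BB^+}^*$ takes their representable modules to perfect modules. It therefore preserves perfectness. Now remove the handles one at a time, using Proposition 3.5(3). $\square$

### 4.3. Invariance

**Theorem 4.4.** *Up to quasi-isomorphism, $A(\alpha)$ and $D(\beta)$ depend only on the bordered three-manifolds that $\alpha$ and $\beta$ represent.*

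*Proof.* We treat $D$; the proof for $A$ is identical. A *tunnel system* $t$ in $Y$ is a finite union of disjoint properly embedded arcs whose exterior is a handlebody. It is *marked* if the arcs are framed and each joins the two feet of a tab. A marked system identifies the boundary of its exterior with some $\Sigma_I$, with the $a_j$ as the belt circles of the arcs. It therefore determines a module $D(t)$. Every diagram for $Y$ arises in this way.

*(a) Removing an arc.* Suppose that the belt circle of an arc $t_0$ is primitive in the exterior of $t$. Then $t\setminus t_0$ is a tunnel system. By (4.2) and Proposition 3.5(3), $D(t)\simeq D(t\setminus t_0)$.

*(b) Moving an arc.* Let $E$ be the exterior of $t\setminus t_0$. Let $t_0'$ be properly isotopic to $t_0$ in $E$, with its ends at the feet of an unused tab, and with any framing. We claim that replacing $t_0$ by $t_0'$ does not change $D$.

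Take a parallel copy of $t_0$ and isotope it to $t_0'$. Generically, the tracks of its ends miss the ends of $t_0$. Extend the motion of the ends to an ambient isotopy of $E$ supported near $\partial E$ and away from $t_0$. This carries the copy to an arc $t_1$ which is isotopic to $t_0'$ relative to its ends, and is still disjoint from and parallel to $t_0$.

The arc $t_1$ is boundary parallel in the exterior of $t$, so $t\cup t_1$ is a tunnel system. The rectangle between $t_0$ and $t_1$ gives a meridian meeting each of their belt circles once. Applying (a) to each of the two arcs proves the claim.

*(c) Changing the marking.* Suppose that two marked systems are isotopic through tunnel systems whose ends are free to move. Using (b), move their arcs one at a time until corresponding ends agree. The two systems then differ by a pure braid on $F$ and by framings. The pure braid group is generated by pushes of a single point. Each such push, and each change of framing, is realized by two applications of (b). So $D(t)$ does not depend on the marking.

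By the Reidemeister–Singer theorem for manifolds with boundary, any two tunnel systems are related by isotopies, slides of one arc over another, and the addition or removal of a trivial arc (see [Sch02], or [LOT18, Proposition 4.10]). These moves are covered by (c), (b) and (a) respectively. $\square$

We may now write $A(Y_1)$ and $D(Y_2)$.

## 5. Tensor products

### 5.1. Closed three-manifolds

**Proposition 5.1.** *Let $B\subset K$, $j\notin K$ and $\alpha\in\mathcal F_K$. Put $\alpha^+=\Phi_{KK^+}\alpha$. There is a quasi-isomorphism of right $\mathcal F_{B^+}$-modules*
$$(\Phi_{BB^+})_!\,\Phi_{BK}^*h^\alpha\simeq\Phi_{B^+K^+}^*h^{\alpha^+}.$$

*Proof.* Write $L=\Phi_{BK}^*h^\alpha$ and $M=\Phi_{B^+K^+}^*h^{\alpha^+}$. The functor $\Phi_{KK^+}$ gives a module map $h^\alpha\to\Phi_{KK^+}^*h^{\alpha^+}$. Restrict it along $\Phi_{BK}$, and use the isomorphisms
$$\Phi_{KK^+}\circ\Phi_{BK}\cong\Phi_{BK^+}\cong\Phi_{B^+K^+}\circ\Phi_{BB^+}.$$
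We obtain a map $L\to\Phi_{BB^+}^*M$. Let $\Pi:(\Phi_{BB^+})_!L\to M$ be its adjoint.

The objects on which $\Pi$ is a quasi-isomorphism are closed under cones and summands. Present $\Sigma_{B^+}$ as a branched double cover with $c_1=a_j$. By Theorem 3.9 and Lemma 3.8, it suffices to consider objects $\beta$ in which $a_j$ is a meridian or is primitive.

Take $G$ and $e$ from Lemma 4.1. By (4.2), $e$ induces a quasi-isomorphism
$$L(G)\simeq L\otimes h_G\longrightarrow L\otimes\Phi_{BB^+}^*h_\beta=\big((\Phi_{BB^+})_!L\big)(\beta).$$
On homology it sends $x$ to $x\otimes e$, and $\Pi$ sends $x\otimes e$ to $\Phi(x)\cdot\Phi(e)$. The composite is thus the quasi-isomorphism of Lemma 4.1. Hence $\Pi$ is a quasi-isomorphism on $\beta$. $\square$

**Theorem 5.2.** *Let $Y_1$ and $Y_2$ be compact connected oriented three-manifolds with $\partial Y_1=F=-\partial Y_2$, where $F$ is connected of genus $k\ge1$. There is a homotopy equivalence of ungraded complexes over $\mathbb F[[U]]$*
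$$\mathbf{CF}^-(Y_1\cup_FY_2)\simeq A(Y_1)\otimes_{\mathcal B_k}D(Y_2).$$

*Proof.* By Theorem 4.4, we may represent $Y_1$ by $\alpha\in\mathcal F_J$ and $Y_2$ by $\beta\in\mathcal F_I$, with $I\cap J=\emptyset$. Write $a_I=\{a_j:j\in I\}$, and similarly for $J$.

Start with $B=\emptyset$ and $K=J$, and apply Proposition 5.1 once for each element of $I$. With Proposition 3.5(3), this gives
$$(\Phi_{\emptyset I})_!A(\alpha)\simeq\Phi_{I,I\cup J}^*\,h^{\alpha\cup a_I}.$$
Evaluating on $\beta$, we get
$$A(\alpha)\otimes_{\mathcal F_\emptyset}D(\beta)\simeq\mathbf{CF}^-(\Sigma_{I\cup J},\ \alpha\cup a_I,\ \beta\cup a_J,\ z).$$
By Theorem 3.9, the left side is the tensor product over $\mathcal B_k$.

The manifold $Y_1\cup Y_2$ is built from the handlebody of $\alpha$ by attaching two-handles along $a_J$, then one-handles with belt circles $a_I$, and then the handlebody of $\beta$. The one-handles are attached away from $a_J$, so they can be attached first. The diagram on the right is therefore a Heegaard diagram for $Y_1\cup Y_2$. $\square$

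No boundedness hypothesis is needed, and the tensor product can be made finite. By Proposition 4.3, there is a module $D'$ such that $D(Y_2)\oplus D'$ is a finite iterated cone of representable modules. The cone of the idempotent projecting onto $D'$ is a finite bounded type D structure $T$ over $\mathcal B_k$, and it represents $D(Y_2)^{\oplus2}$. So for every $Y_1$, the finite complex $A(Y_1)\boxtimes T$ is homotopy equivalent to two copies of $\mathbf{CF}^-(Y_1\cup Y_2)$.

### 5.2. Satellites

Enlarge $F^\circ$ by one more half-disk, containing a second basepoint $w$, and extend $\lambda$ over it. All the attaching sets used so far miss a short arc from $w$ to $z$. A *doubly pointed bordered diagram* is an exact attaching set $\alpha$ in the enlarged $\Sigma_J^\circ$ which misses $w$, but may cross this arc.

Such a diagram determines a knot $\kappa\subset Y_1$. One joins $w$ to $z$ in the handlebody of $\alpha$, avoiding its compressing disks, and returns along the short arc. Every knot in $Y_1$ arises in this way: choose a Heegaard splitting in which the knot is a core of the handlebody, and push the dual circle across $w$.

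Given such an $\alpha$, in general position, adjoin it to $Q_J$ at level $0$. Extend the data to the new chains subject to $(*)$, leaving the old data unchanged. Count polygons with weight $U^{n_w}V^{n_z}$, and take limits as before. Polygons which do not involve $\alpha$ have $n_w=n_z$. So $\mathbf{CF}^-(\alpha,-)$ is an $\mathbb F[[U,V]]$-linear right module over $\mathcal O_J$, on which the variable of $R$ acts as $UV$.

Continuation cycles act on this module by quasi-isomorphisms, by the handleslide invariance of knot Floer homology. By Lemma 2.1 it extends to a module $h^\alpha$ over $\mathcal F_J$. Put $A(\alpha,w)=\Phi_{\emptyset J}^*h^\alpha$.

**Theorem 5.3.** *Let $(\alpha,w)$ represent a knot $\kappa\subset Y_1$. For every $Y_2$ with boundary $-F$, there is a homotopy equivalence of ungraded complexes over $\mathbb F[[U,V]]$*
$$\mathbf{CFK}^-(Y_1\cup_FY_2,\kappa)\simeq A(\alpha,w)\otimes_{\mathcal B_k}D(Y_2).$$

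*Proof.* The construction above also gives a module for each stabilization of $\alpha$. Lemma 3.2 was proved one class $\psi$ at a time, so it holds with the new weights. Thus $x\mapsto x\theta$ defines the module maps $h^\alpha\to\Phi_{KK^+}^*h^{\alpha^+}$ used in Proposition 5.1.

Lemma 4.1 holds for these modules, with the same $G$ and $e$. To see this, reduce modulo $(U,V)$ and use the version of (H4) for knots. The proofs of Proposition 5.1 and Theorem 5.2 use no other property of $\alpha$, since split-generation is applied only to $\beta$. Finally,
$$(\Sigma_{I\cup J},\ \alpha\cup a_I,\ \beta\cup a_J,\ w,\ z)$$
is a doubly pointed diagram for $\kappa$ in $Y_1\cup Y_2$. $\square$

Taking $Y_1$ to be a solid torus and $Y_2$ a knot exterior gives all satellite knots. Taking $Y_2$ to be the exterior of a string link with $k$ strands gives infection by that string link.

For knots in $S^3$, the absence of gradings does not affect the usual concordance invariants. The bigraded complex of such a knot over $\mathbb F[U,V]$ decomposes uniquely, up to homotopy, into indecomposable summands. Exactly one of these is not acyclic after inverting $UV$. It determines $\tau$, $\varepsilon$, $\Upsilon$ and the invariants $V_s$.

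**Proposition 5.4.** *For a knot in $S^3$, the ungraded homotopy type of $\mathbf{CFK}^-$ over $\mathbb F[[U,V]]$ determines this summand, with its bigrading.*

*Proof.* Let $C$ and $C'$ be the bigraded complexes of two knots, with distinguished summands $C_0$ and $C_0'$. Let $f$ and $f'$ be inverse homotopy equivalences between their ungraded completions. The homogeneous components $f_\delta$ and $f'_\delta$ are chain maps, and
$$\sum_\delta f'_{-\delta}\circ f_\delta\simeq\mathrm{id}.$$
The sum is finite, because the bidegrees of maps in either direction are bounded above.

The ring of degree zero endomorphisms of $C_0$ up to homotopy is finite dimensional and local. So one term of the sum induces an automorphism of $C_0$. Hence a shift of $C_0$ is a summand of $C'$, and it must be $C_0'$. Setting either $U$ or $V$ equal to $1$ turns both $C_0$ and $C_0'$ into the Floer complex of $S^3$ with its standard grading. The shift is therefore zero. $\square$

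## References

[AS10] M. Abouzaid and P. Seidel, *An open string analogue of Viterbo functoriality*, Geom. Topol. 14 (2010).

[Aur10] D. Auroux, *Fukaya categories of symmetric products and bordered Heegaard-Floer homology*, arXiv:1001.4323.

[Coh24] J. Cohen, *An Ozsváth–Szabó-type spectral sequence for links in $S^1\times S^2$*, arXiv:2403.09790.

[Cul14] L. Culler, *3-manifolds modulo surgery triangles*, arXiv:1410.3755.

[FM12] B. Farb and D. Margalit, *A primer on mapping class groups*, Princeton University Press, 2012.

[GPS20] S. Ganatra, J. Pardon and V. Shende, *Covariantly functorial wrapped Floer theory on Liouville sectors*, Publ. Math. IHÉS 131 (2020).

[Han23] J. Hanselman, *Knot Floer homology as immersed curves*, arXiv:2305.16271.

[HHSZ22] K. Hendricks, J. Hom, M. Stoffregen and I. Zemke, *Naturality and functoriality in involutive Heegaard Floer homology*, arXiv:2201.12906.

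[Juh16] A. Juhász, *Cobordisms of sutured manifolds and the functoriality of link Floer homology*, Adv. Math. 299 (2016).

[Lip06] R. Lipshitz, *A cylindrical reformulation of Heegaard Floer homology*, Geom. Topol. 10 (2006).

[LOT18] R. Lipshitz, P. Ozsváth and D. Thurston, *Bordered Heegaard Floer homology*, Mem. Amer. Math. Soc. 254 (2018).

[LOT23] R. Lipshitz, P. Ozsváth and D. Thurston, *Bordered $HF^-$ for three-manifolds with torus boundary*, arXiv:2305.07754.

[LP11] Y. Lekili and T. Perutz, *Fukaya categories of the torus and Dehn surgery*, arXiv:1102.3160.

[MO10] C. Manolescu and P. Ozsváth, *Heegaard Floer homology and integer surgeries on links*, arXiv:1011.1317.

[OS03] P. Ozsváth and Z. Szabó, *Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary*, Adv. Math. 173 (2003).

[OS04a] P. Ozsváth and Z. Szabó, *Holomorphic disks and topological invariants for closed three-manifolds*, Ann. of Math. 159 (2004).

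[OS04b] P. Ozsváth and Z. Szabó, *Holomorphic disks and knot invariants*, Adv. Math. 186 (2004).

[OS05] P. Ozsváth and Z. Szabó, *On the Heegaard Floer homology of branched double-covers*, Adv. Math. 194 (2005).

[OS06] P. Ozsváth and Z. Szabó, *Holomorphic triangles and invariants for smooth four-manifolds*, Adv. Math. 202 (2006).

[OS08] P. Ozsváth and Z. Szabó, *Holomorphic disks, link invariants and the multi-variable Alexander polynomial*, Algebr. Geom. Topol. 8 (2008).

[Ras03] J. Rasmussen, *Floer homology and knot complements*, Ph.D. thesis, Harvard University, 2003.

[Sch02] M. Scharlemann, *Heegaard splittings of compact 3-manifolds*, in Handbook of Geometric Topology, North-Holland, 2002.

[Sei08] P. Seidel, *Fukaya categories and Picard–Lefschetz theory*, European Mathematical Society, 2008.

[Set25] S. Sethi, *Bordered Heegaard Floer modules for satellite operations using planar graphs*, arXiv:2506.04222.

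[Zem15] I. Zemke, *Graph cobordisms and Heegaard Floer homology*, arXiv:1512.01184.

[Zem21] I. Zemke, *Bordered manifolds with torus boundary and the link surgery formula*, arXiv:2109.11520.

[Zem23] I. Zemke, *A general Heegaard Floer surgery formula*, arXiv:2308.15658.
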